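\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cK{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\fk{\mathfrak{k}}
\def\e{\epsilon}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}

\begin{document}

\title{Weak $G_2$ metrics beyond squashing over the Plebanski-Demianski and other toric orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct compact 7-manifolds of proper weak $G_2$ holonomy which are neither homogeneous nor squashed tri-Sasaki. They include all the Eschenburg spaces whose weights lie in an open set, and this set contains every tri-Sasaki space $\cS(p_1,p_2,p_3)$ over a Plebanski-Demianski orbifold. On infinitely many homotopy types the new Einstein metrics have positive sectional curvature and connected isometry group $T^3$. Infinitely many of the spaces $\cS(p_1,p_2,p_3)$ are shown to carry a third Einstein metric, again of weak $G_2$ holonomy. Examples with any positive second Betti number are also obtained.
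\end{abstract}

\section{An outline of the idea}

A compact 7-manifold with a Killing spinor gives a supersymmetric $AdS_4$ background of eleven dimensional supergravity. When there are two or three such spinors, complex geometry and quotient constructions supply many examples. The case of a single spinor, that is, of proper weak $G_2$ holonomy, is much less accessible.

In \cite{San} tri-Sasaki metrics with $T^3$ symmetry were written down over the quaternion K\"ahler limit of the Plebanski-Demianski metrics, each with its squashed weak $G_2$ partner. Compact versions of this doublet live on the spaces $\cS(p)=\cS(p_1,p_2,p_3)$ of \cite{BGM}, over the orbifolds of \cite{GL}. More general toric examples have arbitrary $b_2$ \cite{BGMR}, and their bases are known explicitly \cite{CP}. For a long time, however, every known compact simply connected proper example was homogeneous or squashed \cite{FKMS,GS}.

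There has been recent progress. The local theory with $T^3$ symmetry is developed in \cite{RS}. Salamon and Singhal \cite{SS} found a cohomogeneity one example on the Berger space by a computer assisted proof. Zhou \cite{Zhou} describes examples with large Betti numbers and little symmetry, made by gluing in small Taub-NUT regions; the analytic details in dimension seven are omitted there.

Here we obtain new families by a different method, which keeps the curvature bounded. We prove the following.
\begin{itemize}
\item For each $b\geq1$, infinitely many homotopy types with $b_2=b$ carry proper weak $G_2$ metrics with connected isometry group $T^3$ (Theorem \ref{t1}). Such a metric cannot be homogeneous or squashed.
\item Every Eschenburg space with weights projectively close enough to those of some $\cS(p)$ has a proper weak $G_2$ metric. Near $\cS(1,1,1)$ these metrics have positive sectional curvature (Theorem \ref{t2}).
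\item For generic $p$ with ratios close to one, the doublet on $\cS(p)$ is part of a triplet (Theorem \ref{t3}).
\end{itemize}
The positively curved Einstein metrics on Eschenburg spaces previously known to us are homogeneous \cite{Wang} or come from tri-Sasaki geometry \cite{Dea}, and all have non abelian symmetry.

The idea is to write a squashed space as a torus quotient $P/K$, and to tilt $K$ slightly inside a larger torus which contains a Reeb direction. The topology of the quotient jumps, but the equations for invariant forms change continuously. By results of Nagy and Semmelmann \cite{NS2}, the only obstruction to solving them will come from the eigenvalue $24$ of the Laplacian of the base orbifold. We show that this eigenvalue is absent on invariant functions for the base of every $\cS(p)$ except $CP(2)$. For $CP(2)$ a degree argument overcomes the obstruction.

Several ingredients have precedents. Changing the torus is Swann's twist \cite{Swann}, and the comparison of quotients with nearby weights goes back to Eschenburg \cite{Esch}. Nearly K\"ahler orbifolds with weights close to homogeneous ones are announced in \cite{Zhou}. Auxiliary unknowns which vanish a posteriori were used in related problems in \cite{Fos,Zhou}.

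\section{Weak $G_2$ metrics on tilted quotients}

\subsection{Weak $G_2$ and tri-Sasaki spaces in brief}

Let $\varphi$ be a $G_2$ structure and $\psi=*\varphi$. The 3-forms and 4-forms split into parts of dimension $1$, $7$ and $27$, with $\Lambda^3_7=\{i_Y\psi\}$ and $\Lambda^4_7=\{X\wedge\varphi\}$. For a fixed orientation $\varphi=\Theta(\psi)$ is a smooth pointwise function of $\psi$, with derivative
$$
J=*\left(\tfrac34\pi_1+\pi_7-\pi_{27}\right).
$$
Every $G_2$ structure satisfies \cite{Bry}
\be\label{bianchi}
d\psi=0\quad\Longrightarrow\quad\pi_7\,d\varphi=0 .
\ee
The structure has weak $G_2$ holonomy if $d\varphi=\tau\psi$, and we fix $\tau=12/\sqrt5$. The metric is then Einstein with constant $\Lambda=54/5$. On a compact simply connected manifold it is either Sasaki-Einstein up to scale, or it has exactly one Killing spinor \cite{FKMS}. In the second case it is called proper. Its cone then has holonomy $Spin(7)$, and its Killing fields preserve $\varphi$.

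Let $M$ be a compact simply connected tri-Sasaki 7-manifold, with Reeb fields $\xi_a$ and dual forms $\eta^a$. Its quaternion K\"ahler base orbifold has a metric $g_q$ with $Ric=12g_q$. The squashed structure \cite{FKMS,GS} is
\be\label{squash}
\varphi=5^{-3/2}\eta^{123}+5^{-1/2}\sum_a\eta^a\wedge\omega_a,\qquad g=\tfrac15\sum_a(\eta^a)^2+g_q ,
\ee
where $\omega_a=\frac12d\eta^a+\eta^{bc}$ for cyclic $abc$. It solves $d\varphi=\tau\psi$. The linearization of this equation is
$$
D\chi:=dJ\chi-\tau\chi=0,
$$
and we put $\cK=\{\kappa\in\Omega^4_{27}:\ d{*\kappa}=-\tau\kappa\}$. We need four known facts.

\medskip
(A) $b_3(M)=b_4(M)=0$ \cite{GS}.

\medskip
(B) The solutions of $D\chi=0$ are the forms $L_Y\psi+\kappa$ with $\kappa\in\cK$.

For transverse traceless metric variations $h$ this is \cite[Theorem 3.5 and Proposition 4.1]{AS}. In general $h$ solves the linearized Einstein equation, and we make it transverse by subtracting a Lie derivative. Then $\Delta\,{\rm tr}\,h=\Lambda\,{\rm tr}\,h$, so ${\rm tr}\,h=0$ by the Lichnerowicz bound. This also covers $\chi$ of high Sobolev class, because the gauge fixed solution is smooth by elliptic regularity.

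\medskip
(C) By \cite[Theorem 1.1]{NS2}, the map
$$
f\mapsto\tfrac{\sqrt5}{6}L_{\nabla f}\varphi+\tfrac{12}{\sqrt5}f\left(\varphi-\tfrac{2}{5\sqrt5}\eta^{123}\right)-2\,i_{\nabla f}{\rm vol}_q
$$
is an isomorphism from the functions on the base with $\Delta f=24f$ onto $*\cK$. The value of this 3-form on $(\xi_1,\xi_2,\xi_3)$ is $-\frac{12}{25}f$.

\medskip
(D) For $M=N(1,1)=\cS(1,1,1)$, whose base is $CP(2)$, we have $\cK\simeq\mathfrak{su}(3)$ \cite{AS}. Every nonzero $\kappa\in\cK$ is obstructed at second order \cite[Theorems 1.1 and 1.2]{NS1}. This means that $\int\Theta''(\kappa,\kappa)\wedge\kappa'\neq0$ for some $\kappa'\in\cK$. (The form $Q_2(\kappa)$ used in \cite{NS1} differs from $\Theta''(\kappa,\kappa)$ by a multiple of $\varphi$, which drops out of the integral.)

\medskip
We will also use that the properness of (\ref{squash}) can be read from the curvature at a point. A Sasaki-Einstein metric with $\Lambda=54/5$ has a unit vector $\xi$ such that
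\be\label{sas}
R(X,Y)\xi=\tfrac95\big(g(Y,\xi)X-g(X,\xi)Y\big).
\ee
The fibres of (\ref{squash}) are totally geodesic with curvature $5$. For vertical $X,Y$, the vertical part of (\ref{sas}) therefore forces $\xi$ to be horizontal. But mixed planes have curvature $1/5$ and not $9/5$. So (\ref{sas}) has no unit solution, and by compactness neither does it for any nearby curvature tensor.

\subsection{A general deformation scheme}

Suppose that $M=P/K$, where $P$ is a compact manifold with an action of a compact connected group $G$, and $K$ is a central torus of $G$ acting freely. We assume that $G$ preserves the tri-Sasaki structure up to rotations of the $\xi_a$, so that it preserves (\ref{squash}).

Let $\fk_\e$ run over the subspaces of the centre of ${\rm Lie}\,G$ of dimension $\dim K$, where $\e$ is a local coordinate on the Grassmannian and $\fk_0={\rm Lie}\,K$. We call $\e$ \emph{admissible} if $\fk_\e$ is the Lie algebra of a torus $K_\e$ acting freely, and then we write $M_\e=P/K_\e$.

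Choose a $G$-invariant horizontal distribution $\mathcal H$ for $P\to M$. For small $\e$ it is also complementary to the $\fk_\e$-orbits. Let ${\rm pr}_\e:TP\to\mathcal H$ be the projection along these orbits. Restriction to $\mathcal H$ identifies the invariant $\fk_\e$-basic forms on $P$ with the invariant forms on $M$. The exterior derivative of $P$ then becomes an operator $d_\e$ on invariant forms of $M$, with $d_\e^2=0$. For admissible $\e$ this is just the invariant de Rham complex of $M_\e$.

When evaluated on horizontal lifts, $d_\e$ and $d$ differ only through the terms $({\rm pr}_\e-{\rm pr}_0)[Y_i,Y_j]$, which are tensorial. Hence $d_\e-d$ has order zero, depends smoothly on $\e$ and vanishes at $\e=0$.

In the rest of this subsection all forms are $G$-invariant, and norms and adjoints refer to (\ref{squash}). By (A), the operator $\Delta_\e=d_\e d_\e^*+d_\e^*d_\e$ is invertible on 4-forms for small $\e$. Thus $d_\e$-closed 4-forms are $d_\e$-exact, and the orthogonal projection onto them is
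$$
\Pi_\e=d_\e d_\e^*\Delta_\e^{-1}.
$$
It is smooth in $\e$ on each Sobolev space. Since $\|\Pi_\e-\Pi_0\|<1$, the map $\Pi_0$ is injective on the image of $\Pi_\e$. We fix $k=10$ and denote by $\mathcal E^k$ the closed 4-forms of class $H^k$.

\bigskip
\textit{The linear problem}
\medskip

Consider the operator
$$
\mathcal L(\alpha,X,\beta)=D\,d\alpha-X\wedge\varphi+d^*\beta
$$
from $H^{k+1}(\Lambda^3)\oplus H^{k-1}(\Lambda^1)\oplus H^k(\Lambda^5)$ to $H^{k-1}(\Lambda^4)$. We claim that its principal symbol, with each unknown taken at its own order, is onto. For a unit covector $e$ write $\varphi=e\wedge\omega+\Omega_+$, where $(\omega,\Omega_++i\Omega_-)$ is the $SU(3)$ structure of $e^\perp$. Then
$$
\Lambda^4=\Lambda^4e^\perp\oplus e\wedge\left(\R\Omega_+\oplus(\omega\wedge e^\perp)\oplus\R\Omega_-\oplus\Lambda^3_{12}\right).
$$
The unknown $\beta$ produces $\Lambda^4e^\perp$. Modulo this, $X$ produces the next two summands. The symbol on $\alpha$ is $e\wedge J(e\wedge\alpha)$ up to sign. Now $e\wedge\Omega_+$ lies in $\Lambda^4_7$ and $e\wedge\Lambda^3_{12}$ lies in $\Lambda^4_{27}$, so $J=\pm*$ on both, and they produce the last two summands. This proves the claim.

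Consequently the range of $\mathcal L$ is the orthogonal complement of $\ker\mathcal L^*$, which is a finite dimensional space of smooth forms. Since $J\chi\wedge\chi'=J\chi'\wedge\chi$, integration by parts shows that $*\gamma\in\ker\mathcal L^*$ exactly when
$$
d{*\gamma}=0,\qquad\pi_7\gamma=0,\qquad D\,d\gamma=0 .
$$
The elements of $*\cK$ solve these equations. Conversely, for any solution (B) gives $d\gamma=d\,i_Y\psi+\kappa$. Put $\gamma'=\gamma+\tau^{-1}{*\kappa}$. This form is coexact by (A), it satisfies $\pi_7\gamma'=0$, and $\gamma'-i_Y\psi$ is closed. Therefore $\|\gamma'\|^2=\langle\gamma',i_Y\psi\rangle=0$. We conclude that $\ker\mathcal L^*$ is the invariant part $\cK^G$ of $\cK$.

The decomposition above also shows that the order zero operator $X\mapsto\Pi_0(X\wedge\varphi)$ has injective symbol. Let $\mathcal X$ be the space of $H^{k-1}$ 1-forms which are $L^2$-orthogonal to its kernel. Then
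\be\label{coer}
\langle\pi_7\Pi_0(X\wedge\varphi),X\wedge\varphi\rangle=\|\Pi_0(X\wedge\varphi)\|^2\geq c\|X\|^2,\qquad X\in\mathcal X,
\ee
with $c>0$. Applying $\Pi_0$ to $\mathcal L$, we find that
$$
L:\mathcal E^k\oplus\mathcal X\to\mathcal E^{k-1},\qquad L(\chi,X)=D\chi-\Pi_0(X\wedge\varphi)
$$
has as its range the orthogonal complement of $\cK^G$.

\bigskip
\textit{The nonlinear problem}
\medskip

Take any smooth family $\psi_\e$ of $d_\e$-closed forms with $\psi_0=\psi$, for instance $\Pi_\e\psi$. Define
$$
\psi'=\psi_\e+\Pi_\e\chi,\qquad
\mathcal F(\e,\chi,X)=\Pi_0\big[\,d_\e\Theta(\psi')-\tau\psi'-\Pi_\e(X\wedge\varphi)\,\big].
$$
Near the origin this is a smooth map into $\mathcal E^{k-1}$. It vanishes at the origin, where its derivative in $(\chi,X)$ is $L$.

Suppose that $\mathcal F=0$ at a point near the origin with $\e$ admissible. The bracket is $d_\e$-closed, so it vanishes. Let $\pi_7'$ be the projection defined by $\psi'$. Then (\ref{bianchi}) on $M_\e$ gives $\pi_7'\Pi_\e(X\wedge\varphi)=0$. The operator $\pi_7'\Pi_\e$ is close to $\pi_7\Pi_0$ in norm, so (\ref{coer}) forces $X=0$. Hence $\varphi'=\Theta(\psi')$ is a weak $G_2$ structure on $M_\e$.

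Its metric is Einstein, and so it is smooth in harmonic coordinates \cite{DK}. The same holds for $\varphi'$, because $\nabla\varphi'=\frac\tau4{*\varphi'}$. The curvature of $M_\e$ is given by O'Neill's formula for a metric on $P$ which, with the vertical distribution, depends continuously in $C^2$ on $(\e,\chi)$. It is therefore uniformly close to the curvature of $M$. In particular (\ref{sas}) has no unit solution.

It remains to solve $\mathcal F=0$. Write $(\chi,X)=(w,0)+\sigma$, with $w\in\cK^G$ and $\sigma$ in a closed complement of $\ker L$. By the implicit function theorem there is a unique small $\sigma(\e,w)$ for which $\mathcal F$ lies in $\cK^G$. We call this value $\Phi(\e,w)$. Both $\sigma$ and $\partial_w\sigma$ vanish at the origin, so Taylor expansion gives
\be\label{quad}
\langle\Phi(0,w),\kappa\rangle=\tfrac12\langle d\Theta''(w,w),\kappa\rangle+O(|w|^3)
=-\tfrac\tau2\int\Theta''(w,w)\wedge\kappa+O(|w|^3)
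\ee
for $\kappa\in\cK^G$. Together with (C), this proves the following.

\begin{prop}\label{p1}
Each sufficiently small zero $(\e,w)$ of $\Phi$ with $\e$ admissible gives a $G$-invariant weak $G_2$ structure on $M_\e$ which is not Sasaki-Einstein. Its curvature tends uniformly to that of (\ref{squash}) as $(\e,w)\to0$. If $24$ is not an eigenvalue of the Laplacian on the $G$-invariant functions of the base, such a structure exists for every small admissible $\e$.
\end{prop}

\subsection{The toric family}

Let $v_1,\dots,v_n\in\Z^2$, $n\geq3$, be primitive, pairwise independent vectors which generate $\Z^2$. Let $K$ be the kernel of the map $T^n\to T^2$ that they define. The torus $T^n$ acts on $\mathbb H^n$ from the left, with moment maps $\mu_a=\frac12\bar q_aiq_a\in\R^3$, and $Sp(1)$ acts from the right. Put
$$
P=\{q\in S^{4n-1}:\ \mu_a=v_a\cdot u\ \text{ for all $a$, for some }u\in\R^2\otimes\R^3\}.
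$$
At most one $q_a$ vanishes at any point of $P$, and so $K$ acts freely. The quotient $M$ is a simply connected tri-Sasaki manifold with $b_2=n-2$ \cite{BGMR}. The torus
$$
\T=(T^n\times U(1))/\pm1,\qquad U(1)\subset Sp(1),
$$
acts almost effectively on $P$ and contains $K$ with codimension three. We take $G=\T$, except in section \ref{third}.

\bigskip
\textit{Smooth quotients}
\medskip

We show that the admissible $\e$ are dense. There are finitely many isotropy groups $S\subset\T$, all of dimension at most two. Call a triple of characters of $\T$ \emph{good} if, on each $S$, the three have trivial common kernel and any two have finite common kernel.

A basis of the characters trivial on $K$ has the first property. The changes of basis for which the second one fails lie in a proper algebraic subset of $SL(3,\R)$, which cannot contain $SL(3,\Z)$. So a good triple $(\theta_1,\theta_2,\theta_3)$ exists.

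Let $m$ be a common multiple of the orders of the groups $S\cap\ker\theta_1\cap\ker\theta_2$. Adding to $\theta_3$ the $m$-th multiple of any character preserves the first property. The resulting characters have dense directions, and the second property holds on an open dense set of directions. We can thus bring $\theta_3$, then $\theta_2$ and then $\theta_1$ near any prescribed independent directions while the triple stays good. The identity component of the common kernel acts freely, which proves density.

\bigskip
\textit{Topology}
\medskip

Away from the codimension four sets $q_a=0$, the manifold $P$ is a principal $T^n$-bundle over the complement of $n$ disjoint 2-spheres in $S^5$. This base is simply connected, and each coordinate circle has a fixed point in $P$. Hence $\pi_1(P)=1$. Since $b_2(M)=\dim K$, the group $\pi_2(P)$ is finite, and so $H^2(P;\Z)=0$.

It follows that $M_\e$ is simply connected with $b_2=n-2$. In particular the structures of Proposition \ref{p1} are proper. If $\Gamma_\e$ is the character lattice of $K_\e$, the spectral sequence of $P\to M_\e\to BK_\e$ gives the exact sequence
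$$
0\to H^3(M_\e;\Z)\to H^3(P;\Z)\to S^2\Gamma_\e\to H^4(M_\e;\Z).
$$
The middle map is a fixed transgression into $H^4(B\T;\Z)$, followed by restriction of quadratic forms to $\fk_\e$. By (A) it is a real isomorphism at $\e=0$. For small $\e$ it remains one, with determinant bounded away from zero with respect to a fixed inner product on ${\rm Lie}\,\T$. The covolume of $S^2\Gamma_\e$ is proportional to ${\rm Vol}(K_\e)^{1-n}$. Thus $b_3(M_\e)=0$ and
$$
c\,{\rm Vol}(K_\e)^{n-1}\leq|H^4(M_\e;\Z)|<\infty .
$$
Only finitely many subtori have volume below a given bound.

\bigskip
\textit{Isometries}
\medskip

Give $M_\e$ a structure from Proposition \ref{p1}, and let $Z$ be the connected centralizer of the 3-torus $\T/K_\e$ in the isometry group. Take a point where $q_1=0$ and all the $\mu_a$ lie on the axis of $U(1)$. It is fixed by a 2-torus, which acts on the tangent space as a maximal torus of $G_2$. The stabilizer of the point in $Z$ lies in $G_2$ and commutes with this torus, so it has dimension two. The $Z$-orbit is fixed pointwise by the torus, so it has dimension at most one. Hence $\dim Z=3$, and $\T/K_\e$ gives a maximal torus of the isometry group.

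Now let $Y$ be a complex Killing field of weight $\theta$ under $\T$. Bochner's formula gives $\|\nabla Y\|^2=\Lambda\|Y\|^2$. For the field generated by $A\in{\rm Lie}\,\T$, the identity $[A,Y]=\nabla_AY-\nabla_YA$ then yields
$$
|\theta(A)|\leq\sqrt\Lambda\,\sup|A|+\sup|\nabla A| .
$$
The right side is bounded uniformly in $(\e,w)$, as it is computed from uniformly controlled data on $P$. So the roots belong to a fixed finite set of characters. We collect these results.

\begin{prop}\label{p2}
In the toric family the admissible $\e$ are dense. For small $\e$ the $M_\e$ are simply connected with $b_2=n-2$, and any infinite set of them contains infinitely many homotopy types. The isometry groups of the metrics of Proposition \ref{p1} have rank three, and their roots lie in a finite set $\Xi$ of nonzero characters of $\T$ which does not depend on $(\e,w)$. If no element of $\Xi$ vanishes on $\fk_\e$, the connected isometry group is $T^3$.
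\end{prop}

\section{New weak $G_2$ metrics over toric orbifolds}

\subsection{The invariant spectrum from the Gibbons-Hawking form}

Let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of the base on $T^2$-invariant functions. We look for cases with $\lambda_1<24<\lambda_2$. The cone over $M$ has the generalized Gibbons-Hawking form \cite{BD}
$$
g_8=U_{ij}\,du^i\cdot du^j+U^{ij}(d\phi_i+A_i)(d\phi_j+A_j),\qquad U=\sum_a\frac{v_av_a^T}{2|v_a\cdot u|}.
$$
Its squared radius is $R=2\sum|v_a\cdot u|$ and its volume density is $\det U$.

The functions we need are the $SO(3)$-invariant functions $f(u)$ which are homogeneous of degree zero. On $M$ we have $|df|^2=R\,U^{ij}\partial_if\cdot\partial_jf$. Integrating over $R<1$ and performing the radial integral, the Rayleigh quotient becomes $E(f)/m(f)$, where
\be\label{ray}
E=\int_{S^5}\frac1{R^3}\sum_a\frac{|\partial_{v_a^\perp}f|^2}{2|v_a\cdot u|},\qquad
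m=\int_{S^5}\frac{f^2}{R^4}\sum_{a<b}\frac{(v_a\wedge v_b)^2}{4|v_a\cdot u||v_b\cdot u|}.
\ee
Here $v^\perp$ is $v$ rotated by a right angle. A smooth invariant function has derivative $O(|q_a|)$ in $q_a$, so it is Lipschitz in $u$. Conversely a Lipschitz function of $u$ is Lipschitz on $M$. The $\lambda_j$ are therefore the min-max values of $E/m$ over the invariant Lipschitz functions on $S^5$. They do not change when one element of $GL(2,\R)$ is applied to all the $v_a$.

Use this freedom to make $v_1,v_2$ the standard basis, and suppose that $\delta=\sum_{a\geq3}|v_a|$ is small. Let $E_0,m_0,R_0$ be the quantities built from $v_1,v_2$ alone. They describe $S^7$ over the sphere $S^4$ of radius $1/2$, whose invariant eigenvalues begin with $0,16,40$.

On $S^5$ we have $R_0\leq R\leq(1+\delta)R_0$. The weights in $E_0$ and $m_0$ are bounded below. So for every unit vector $v$, Hardy's inequality in codimension three gives
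$$
\int_{S^5}\frac{f^2}{|v\cdot u|^2}\leq C\int_{S^5}\left(|\nabla f|^2+f^2\right)\leq C'(E_0+m_0).
$$
The additional terms in (\ref{ray}) are positive, and their coefficients add up to $O(\delta)$. Hence
$$
(1+\delta)^{-3}E_0\leq E\leq E_0+C\delta\,{\rm Lip}(f)^2,
$$
$$
(1+\delta)^{-4}m_0\leq m\leq m_0+C\delta\,(E_0+m_0).
$$
By the min-max principle, $\lambda_1\to16$ and $\lambda_2\to40$ as $\delta\to0$.

For any $n\geq3$ take $v_1=(N,1)$, $v_2=(1,N)$ and $v_a=(1,3-a)$ for $a\geq3$. These are allowed data for $N\geq2$, and $\delta=O(1/N)$. For large $N$, Propositions \ref{p1} and \ref{p2} give our first result.

\begin{theo}\label{t1}
For every $b\geq1$ there are infinitely many homotopy types of compact simply connected 7-manifolds with $b_2=b$ which carry a proper weak $G_2$ metric with connected isometry group $T^3$. For fixed $b$ and $\Lambda$ their sectional curvatures are uniformly bounded.
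\end{theo}

\subsection{The spectrum of the Plebanski-Demianski orbifolds}

For $n=3$ no smallness assumption is needed. After changes of sign, $\sum p_av_a=0$ with pairwise coprime positive integers $p_a$, and $M=\cS(p)$. Let $t_a$ be proportional to $1/p_a$, with $t_1+t_2+t_3=6$, and put
$$
r_0=-3,\qquad r_a=3-t_a,\qquad Q(z)=\prod_{i=0}^3(z-r_i).
$$
Then $r_b+r_c=t_a=-(r_0+r_a)$, and $Q$ has no cubic term. We assume for now that $p_1<p_2<p_3$, so that $r_0<r_1<r_2<r_3$.

\bigskip
\textit{Separation of variables}
\medskip

By a linear change we take $v_a=t_ae_a$, with $e_1=(1,0)$, $e_2=(0,1)$ and $e_3=(-1,-1)$. The vectors $e_a\cdot u$ are the sides of a triangle in $\R^3$. Write their lengths as $\rho_a=s_b+s_c$ with $s_a\geq0$, and put $s_0=-(s_1+s_2+s_3)$.

The derivative $\partial_{e_1^\perp}$ moves the vertex opposite to the first side. With $f_a=\partial f/\partial s_a$, the law of cosines gives
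$$
\rho_2\rho_3|\partial_{e_1^\perp}f|^2=-s_0s_1f_1^2+s_2s_3(f_2-f_3)^2,
$$
and similarly for the other vertices. Also $\det U=W/(4\rho_1\rho_2\rho_3)$, where $W=\sum t_bt_c\rho_a$. Setting $f_0=0$ and $[c_i]=\sum_{i=0}^3s_ic_i$, we obtain $|df|^2=2RB/W$, with
$$
B=\sum_{i<j}(r_i+r_j)s_is_j(f_i-f_j)^2=[r_i][f_i^2]-2[r_if_i][f_i].
$$
Only differences of the $f_i$ occur, so any extension of $f$ off the hyperplane $\sum s_i=0$ may be used in this formula.

We have $[1]=0$, $[r_i]=R/2$ and $[r_i^2]=-W$. We can therefore define $x$ and $y$ by
$$
h(z):=\sum_i\frac{s_i}{z-r_i}=\frac R2\,\frac{(z-x)(z-y)}{Q(z)},
$$
and the expansion at infinity gives $W=R(x+y)/2$. The conditions $s_a\geq0$ say that $x\in I_+=[r_2,r_3]$ and $y\in I_-=[r_1,r_2]$. Note that $Q\leq0$ on $I_+$, $Q\geq0$ on $I_-$, and $0<x+y<6$.

Differentiating $h(x)=0$ gives $x_i=-1/(h'(x)(x-r_i))$, and likewise for $y$. So $[x_i]=[y_i]=[x_iy_i]=0$, $[x_i^2]=-1/h'(x)$ and $[y_i^2]=-1/h'(y)$. It follows that
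\be\label{pd}
|df|^2=\frac{4|Q(x)|f_x^2+4|Q(y)|f_y^2}{x^2-y^2}.
\ee
Modulo rotations, $d^6u$ is proportional to $\rho_1\rho_2\rho_3\,d^3\rho$, and the $s_a$ are linear in $R$, $R(x+y)$ and $Rxy$. Thus the measure on the base is proportional to $(x^2-y^2)\,dx\,dy$. These are the Plebanski-Demianski coordinates used in \cite{San}.

Let $\alpha_0<\alpha_1<\dots$ and $\beta_0<\beta_1<\dots$ be the eigenvalues of the quadratic forms
$$
\int_{I_+}\left(|Q|F'^2-\ell x^2F^2\right)dx,\qquad\int_{I_-}\left(|Q|F'^2+\ell y^2F^2\right)dy
$$
on the finite energy functions in $L^2(I_\pm)$. These are problems of Legendre type. Their eigenfunctions are the solutions regular at both ends, and the index of an eigenfunction is its number of interior zeros.

Invariant eigenfunctions on $M$ are bounded and have finite energy on $I_+\times I_-$. Conversely, a product of one dimensional eigenfunctions is bounded, has finite energy and is smooth off a subset of $M$ of codimension two, so it lies in $H^1(M)$. By the min-max principle,
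\be\label{count}
\#\{j:\lambda_j<4\ell\}=\#\{(i,j):\alpha_i+\beta_j<0\}.
\ee

We determine the signs by comparison. Let $F$ be smooth on $[r_1,r_3]$ and nonzero at the $r_a$, with $i$ simple zeros in $I_+$ and $j$ in $I_-$. Suppose that $V=(QF')'/F$ is smooth. If $\ell z^2$ is replaced by $V$ in the two forms, then $F$ is an eigenfunction with eigenvalue zero, of index $i$ on $I_+$ and index $j$ on $I_-$. Eigenvalues are monotone in the potential, and so
\be\label{comp}
\begin{aligned}
V(x)-V(y)\geq\ell(x^2-y^2)\ \text{ for all }x>y&\quad\Longrightarrow\quad\alpha_i+\beta_j\geq0,\\
V(x)-V(y)<\ell(x^2-y^2)\ \text{ for all }x>y&\quad\Longrightarrow\quad\alpha_i+\beta_j<0,
\end{aligned}
\ee
where $x\in I_+$ and $y\in I_-$.

\bigskip
\textit{The modes with one node}
\medskip

Put $\zeta=z-1$ and $\delta_a=r_a-1=2-t_a$. Then $\sum\delta_a=0$ and $-4<\delta_1<\delta_2<\delta_3<2$. We have $Q=(\zeta+4)C$, where
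$$
C=\prod_a(\zeta-\delta_a)=\zeta^3-\nu\zeta-\delta_1\delta_2\delta_3,\qquad
\nu=\delta_2^2+\delta_2\delta_3+\delta_3^2\geq\tfrac34\delta_3^2 .
$$
We try $F=(\zeta-\gamma)(\zeta+4)^{2/5}$. Differentiation gives
$$
V=\frac{N(\zeta)}{\zeta-\gamma}+\frac25C'+\frac{4C}{25(\zeta+4)},
$$
$$
N=Q'+\tfrac45C=\tfrac{24}5\zeta^3+12\zeta^2-\tfrac{14}5\nu\zeta-4\nu-\tfrac95\delta_1\delta_2\delta_3 .
$$
The signs of $N$ at $\delta_1,\delta_2,\delta_3$ are $+,-,+$. So $N$ has roots $\gamma_-\in(\delta_1,\delta_2)$ and $\gamma_+\in(\delta_2,\delta_3)$, and on $[\delta_1,\delta_3]$ it is negative exactly between them. For $\gamma=\gamma_\pm$ the function $V$ is smooth, and
\be\label{pot}
V=6z^2+(z-r_2)\,b+{\rm const},\qquad
b=\frac{24}5\gamma-\frac4{25}\,\frac{(\zeta-\delta_1)(\delta_3-\zeta)}{\zeta+4}.
\ee
On $[\delta_1,\delta_3]$ the last quotient lies between $0$ and $\delta_3-\delta_1\leq3\delta_3$.

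To locate $\gamma_\pm$, observe that $-\delta_1\delta_2\delta_3\leq\frac43\nu$. This is clear if $\delta_2\leq0$, and otherwise it follows from $|\delta_1|<4$ and $\nu\geq3\delta_2\delta_3$. For $|\zeta|\leq\delta_3/8<1/4$ we then get
$$
N\leq\tfrac{66}5\zeta^2+\left(\tfrac7{10}-4+\tfrac{12}5\right)\nu<\tfrac14\delta_3^2-\tfrac9{10}\nu<0 .
$$
Since $\delta_1\leq-\delta_3/2$, this shows that $\gamma_+>\delta_3/8$ and $\gamma_-<-\delta_3/8$. Hence $b\geq\frac3{25}\delta_3$ for $\gamma_+$, and $b\leq-\frac35\delta_3$ for $\gamma_-$. By (\ref{pot}),
$$
V(x)-V(y)-6(x^2-y^2)=(x-r_2)\,b(x)+(r_2-y)\,b(y).
$$
Using $x+y<6$ and (\ref{comp}), we conclude that
\be\label{one}
\alpha_1+\beta_0\geq0\ \text{ for }\ell\leq6+\frac{\delta_3}{50},\qquad
\alpha_0+\beta_1<0\ \text{ for }\ell>6-\frac{\delta_3}{10}.
\ee

\bigskip
\textit{The mode with two nodes}
\medskip

Here we use the classical electrostatic argument of Stieltjes. Let $c_1<c_2$ maximize $(c_1-c_2)^2Q(c_1)Q(c_2)$ on $I_-\times I_-$, and take $F=(z-c_1)(z-c_2)$. The critical point equations say that $(QF')'$ vanishes at $c_1$ and $c_2$. So $V$ is a polynomial, namely
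$$
V=10z^2+6(c_1+c_2)z+{\rm const}.
$$
The sum of the two equations is $\sum_i\big(\frac1{c_1-r_i}+\frac1{c_2-r_i}\big)=0$. Pairing $r_1$ with $r_2$ and $r_0$ with $r_3$, it becomes
$$
(c_1+c_2-t_3)A_{12}+(c_1+c_2+t_3)A_{03}=0,
$$
$$
A_{ij}=\frac1{(c_1-r_i)(r_j-c_2)}+\frac1{(c_2-r_i)(r_j-c_1)}.
$$
Since $A_{12}>A_{03}>0$, we have $c_1+c_2>0$. Then (\ref{comp}) gives
\be\label{two}
\alpha_0+\beta_2\geq0\quad\text{for }\ell\leq10 .
\ee

At $\ell=6+\delta_3/50$, by (\ref{one}) and (\ref{two}), only the pairs $(0,0)$ and $(0,1)$ can contribute to (\ref{count}). Both of them contribute as soon as $\ell>6-\delta_3/10$. This bounds $\lambda_2$ from below and $\lambda_1$ from above.

Finally, the forms (\ref{ray}) change by factors close to one when the $t_a$ change slightly, so the $\lambda_j$ are continuous in $t$. Triples of distinct primes are projectively dense among positive triples. The bounds therefore persist when two of the $p_a$ coincide, and we have proved the following.

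\begin{prop}\label{p3}
Let $p\neq(1,1,1)$ be a triple of pairwise coprime positive integers, and let $\delta_3=2-\min t_a>0$. The $T^2$-invariant spectrum of the base of $\cS(p)$ satisfies
$$
\lambda_1\leq24-\tfrac25\delta_3,\qquad\lambda_2\geq24+\tfrac2{25}\delta_3 .
$$
In particular it does not contain $24$.
\end{prop}

It is asked in \cite{NS2} whether a base orbifold other than the sphere can have a nonzero eigenvalue below $24$. We see that all of these do.

\subsection{A check of the formulas}

Two limits have known answers. When all $\delta_a\to0$, the term $b$ in (\ref{pot}) disappears and both modes with one node have $4\ell=24$. This is the first eigenvalue of $CP(2)$, with the correct invariant multiplicity two. When $t_3\to0$, the polynomial $Q$ becomes even and $F=z$ gives $V=4z^2+{\rm const}$. This is the first eigenvalue $16$ of $S^4$.

\subsection{Weak $G_2$ metrics on Eschenburg spaces}

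For $n=3$ the manifold $P$ is defined by $\sum p_a\bar q_aiq_a=0$. Multiplying $q_a$ by $\sqrt{p_a}$ and normalizing identifies it equivariantly with the manifold for $p=(1,1,1)$. If $q=z_1+z_2j$ with $z_1,z_2\in\mathbb C^3$, the equations become $|z_1|=|z_2|$ and $z_1\perp z_2$. So $P=SU(3)$, and $\T$ acts by left and right multiplication with diagonal matrices.

The free circle quotients are exactly the Eschenburg spaces \cite{Esch}
$$
E_{a,b}=SU(3)\big/\big\{g\sim{\rm diag}(e^{ia_j\phi})\;g\;{\rm diag}(e^{-ib_j\phi})\big\},\qquad\sum a_j=\sum b_j .
$$
The weights, modulo a common shift and a common factor, define a point $[a;b]\in\R P^3$. The space $\cS(p)$ corresponds to $[p\,;0,0,p_1+p_2+p_3]$. Near this point Propositions \ref{p1} and \ref{p3} give existence, provided that $p\neq(1,1,1)$.

\bigskip
\textit{The $CP(2)$ case}
\medskip

For $p=(1,1,1)$ the space $\cK^G$ is the Cartan subalgebra of $\cK\simeq\mathfrak{su}(3)$. The quadratic term in (\ref{quad}) is the restriction of an $SU(3)$-equivariant quadratic map from $\cK$ to itself. On traceless hermitian matrices any such map is a multiple of $A\mapsto A^2-\frac13{\rm tr}A^2$, and the multiple is nonzero by (D). Writing the diagonal entries as ${\rm Re}(e^{2\pi ij/3}w)$ with $w\in\mathbb C$, we get
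\be\label{deg}
\Phi(0,w)=c\,\bar w^2+O(|w|^3),\qquad c\neq0 .
\ee
On the boundary of any sufficiently small disc this map has degree $-2$. The same is true of $\Phi(\e,\cdot)$ for small $\e$, so this map has a zero in the disc. Thus Proposition \ref{p1} applies here too.

Moreover the squashed metric on $N(1,1)$ is a normal homogeneous metric on $(SU(3)\times SO(3))/U(2)$ \cite{AS}, and these have positive sectional curvature by Wilking's theorem \cite{Wil}. If the disc and $\e$ are small enough, the new metrics inherit this property. Adding Proposition \ref{p2}, we obtain our main result.

\begin{theo}\label{t2}
There is an open set $\mathcal U\subset\R P^3$, containing the weights of every $\cS(p)$, such that each Eschenburg manifold $E_{a,b}$ with $[a;b]\in\mathcal U$ has a $T^3$-invariant proper weak $G_2$ structure. For a dense set of weights in $\mathcal U$ its connected isometry group is $T^3$. For all weights near $[1,1,1;0,0,3]$ the metric has positive sectional curvature. In particular, infinitely many homotopy types carry positively curved Einstein metrics of cohomogeneity four whose cones have holonomy $Spin(7)$.
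\end{theo}

\subsection{A third Einstein metric on $\cS(p)$}\label{third}

The degree in (\ref{deg}) also gives information on the tri-Sasaki spaces themselves. We start again from $p=(1,1,1)$, now with $G=(T^3\times Sp(1))/\pm1$. Then $\fk_\e=\R p$ with $p$ real. By (C), the space $\cK^G$ and the expansion (\ref{deg}) are the same as before.

As the family $\psi_\e$ we choose the squashed structures themselves. For real $p$ they are defined by (\ref{squash}) and $\psi_\e=\tau^{-1}d\varphi$, where the $\eta^a$ are the standard contact forms of $S^{11}$ restricted to $\sum p_a\bar q_aiq_a=0$. These forms are $\fk_\e$-basic and depend smoothly on $p$. They solve the equation for the dense set of coprime triples, and hence for all $p$. So $\sigma(\e,0)=0$ and $\Phi(\e,0)=0$.

Let $\varphi'$ be the 3-form on $P$ attached to $(\e,w)$, and consider the function
$$
\upsilon(\e,w)=\varphi'(\xi_1,\xi_2,\xi_3).
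$$
It depends smoothly on $(\e,w)$, and $\upsilon(\e,0)=5^{-3/2}$ is constant. By (C), $\partial_w\upsilon(0,0)$ is injective and its image consists of eigenfunctions with eigenvalue $24$. So for small $(\e,w)$ the oscillations over $P$ satisfy
\be\label{osc}
{\rm osc}\,\big(\partial_w\upsilon(\e,0)\,w\big)\geq c|w|,\qquad{\rm osc}\,\upsilon(\e,w)\geq c|w|,
\ee
for some $c>0$.

Let $\e\neq0$ be small and correspond to a pairwise coprime triple $p$. We claim that $w=0$ is a nondegenerate zero of $\Phi(\e,\cdot)$. Suppose that $\partial_w\Phi(\e,0)\,w=0$, and let $\dot\psi,\dot X$ be the variations of $\psi',X$ in the direction $w$. With $D$ now the operator of the squashed $\cS(p)$, we have
$$
D\dot\psi=\Pi_\e(\dot X\wedge\varphi).
$$
The derivative of (\ref{bianchi}) gives $\pi_7D\dot\psi=0$ on $\cS(p)$, so $\dot X=0$ by (\ref{coer}) as before. Then (B), (C) and Proposition \ref{p3} imply, after averaging over $G$, that $\dot\psi=L_Y\psi_\e$ with $Y$ invariant. As $Y$ commutes with the $\xi_a$, the variation of $\upsilon$ is $Y(5^{-3/2})=0$. By (\ref{osc}) we get $w=0$, as claimed.

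The zero $w=0$ thus contributes $\pm1$ to a total degree of $-2$, so there is another zero $w\neq0$. It gives a $G$-invariant, positively curved, proper weak $G_2$ structure on $\cS(p)$. By (\ref{osc}) its function $\upsilon$ is not constant.

It remains to see that this is not a squashed structure for some other choice of Reeb fields. Assume that $p$ is not annihilated by any nonzero restriction to ${\rm Lie}\,T^3$ of an element of $\Xi$. The roots of the isometry group vanish on $p$, so they vanish on all of ${\rm Lie}\,T^3$. The rank is three, and hence the isometry algebra is $\R^2\oplus\mathfrak{sp}(1)$. If the metric were squashed, its Reeb fields would span this $\mathfrak{sp}(1)$. By uniqueness of the Killing spinor $\varphi'$ would be the squashed form up to sign, and $\upsilon$ would be constant. This contradiction proves our last result.

\begin{theo}\label{t3}
Let $p_1,p_2,p_3$ be pairwise coprime, with ratios sufficiently close to one, and outside a fixed finite union of planes through the origin. Then $\cS(p)$ carries a proper weak $G_2$ metric of positive sectional curvature, invariant under $T^2\times SU(2)$, which is not homothetic to any tri-Sasaki or squashed tri-Sasaki metric. So $\cS(p)$ has at least three Einstein metrics with Killing spinors.
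\end{theo}

\section{Discussion}

The squashed spaces over the Plebanski-Demianski orbifolds depend on two rational parameters. We have shown that they lie in a family of compact weak $G_2$ spaces with three, in which the $SU(2)$ symmetry of the fibres is generically broken to $U(1)$. Near $N(1,1)$ there is also a second solution which keeps the $SU(2)$. Each new metric gives a $Spin(7)$ cone and an $N=1$ Freund-Rubin background $AdS_4\times M_\e$ with $T^3$ symmetry.

The construction is perturbative. We have no closed formula for the new metrics and no estimate for the size of $\mathcal U$. Whether the family extends to all Eschenburg spaces remains open.

\begin{thebibliography}{99}
\bibitem{San} O. P. Santillan, \emph{Tri-Sasaki 7-metrics over the QK limit of the Plebanski-Demianski metrics}, arXiv preprint, January 2007.
\bibitem{BGM} C. Boyer, K. Galicki and B. Mann, J. Reine Angew. Math. 455 (1994) 183.
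\bibitem{GL} K. Galicki and H. B. Lawson, Math. Ann. 282 (1988) 1.
\bibitem{BGMR} C. Boyer, K. Galicki, B. Mann and E. Rees, Invent. Math. 131 (1998) 321.
\bibitem{CP} D. Calderbank and H. Pedersen, J. Differential Geom. 60 (2002) 485.
\bibitem{FKMS} T. Friedrich, I. Kath, A. Moroianu and U. Semmelmann, J. Geom. Phys. 23 (1997) 259.
\bibitem{GS} K. Galicki and S. Salamon, Geom. Dedicata 63 (1996) 45.
\bibitem{RS} G. Russo and A. Swann, \emph{Nearly parallel $G_2$-structures with torus symmetry}, arXiv:2508.21703.
\bibitem{SS} S. Salamon and R. Singhal, \emph{New inhomogeneous nearly $G_2$-metric on the Berger space and a sine cone desingularisation}, arXiv:2609.37265.
\bibitem{Zhou} Y. Zhou, \emph{A gluing construction for nearly K\"ahler and nearly parallel $G_2$-structures}, arXiv:2612.29430.
\bibitem{Wang} M. Wang, Duke Math. J. 49 (1982) 23.
\bibitem{Dea} O. Dearricott, Ann. Global Anal. Geom. 25 (2004) 59.
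\bibitem{NS2} P.-A. Nagy and U. Semmelmann, \emph{The $G_2$ geometry of 3-Sasaki structures}, arXiv:2101.04494.
\bibitem{Swann} A. Swann, \emph{Twisting Hermitian and hypercomplex geometries}, arXiv:0812.2780.
\bibitem{Esch} J.-H. Eschenburg, Invent. Math. 66 (1982) 469.
\bibitem{Fos} L. Foscolo, J. London Math. Soc. 95 (2017) 586.
\bibitem{Bry} R. Bryant, \emph{Some remarks on $G_2$-structures}, arXiv:math/0305124.
\bibitem{AS} B. Alexandrov and U. Semmelmann, \emph{Deformations of nearly parallel $G_2$-structures}, arXiv:1101.2143.
\bibitem{NS1} P.-A. Nagy and U. Semmelmann, \emph{Deformations of nearly $G_2$ structures}, arXiv:2007.01657.
\bibitem{DK} D. DeTurck and J. Kazdan, Ann. Sci. \'Ecole Norm. Sup. 14 (1981) 249.
\bibitem{BD} R. Bielawski and A. Dancer, Comm. Anal. Geom. 8 (2000) 727.
\bibitem{Wil} B. Wilking, Proc. Amer. Math. Soc. 127 (1999) 1191.
\end{thebibliography}

\end{document}
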